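\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cls}[1]{\ensuremath{\mathsf{#1}}}
\newcommand{\SVL}{\cls{SVL}}
\newcommand{\LWE}{\cls{LWE}}
\newcommand{\IS}{\cls{IteratedSquaring}}
\newcommand{\Gen}{\mathsf{Gen}}
\newcommand{\Merge}{\mathsf{Merge}}
\newcommand{\Halve}{\mathsf{Halve}}
\newcommand{\Chk}{\mathsf{Check}}
\newcommand{\Line}{\mathsf{Line}}
\DeclareMathOperator{\pat}{pat}
\DeclareMathOperator{\cert}{cert}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\tail}{tail}

\title{Are unique solutions hard to find without obfuscation?}
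\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Some games have only one Nash equilibrium, and some functions have only one local maximum.
The cryptographic evidence that such unique solutions are hard to find comes from the Sink-of-Verifiable-Line problem (\SVL), whose hardness has so far required obfuscation or functional encryption.
Hardness results based on the Fiat--Shamir transform avoid these tools, but their instances may have spurious solutions.
Ghosh, Goldberg and Hollender asked whether such results can be extended to instances with a unique solution.
We give such an extension for iterated squaring.
Assuming the polynomial hardness of learning with errors (\LWE), we prove that a polynomial-time algorithm for \SVL\ would compute $x^{2^{2^d}}$ in randomized polynomial time in every explicitly given finite abelian group.
Thus \LWE\ and the worst-case hardness of iterated squaring imply that promise-\cls{UEOPL}, \cls{UPPAD} and bimatrix games with a unique equilibrium are intractable.
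The main step is a deterministic way to merge claims about exponentiation that never loses a false claim.
We also give a reduction from local search to quadratic pseudo-Boolean functions that preserves the number of local optima.
Under the same two assumptions, this refutes the conjecture that pseudo-Boolean functions with a unique local maximum can be maximized in polynomial time, already in degree two.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A total search problem comes with a guarantee that a solution exists.
Sometimes we also know that there is only one.
Uniqueness settles which solution we are looking for, and it is tempting to hope that it also helps us find it.
Hammer et al.~\cite{HSLW} studied \emph{unimax} pseudo-Boolean functions, which have a single local maximum, and it has been conjectured that these can be maximized in polynomial time (see Crama and Hammer~\cite[Chapter~13]{CH}).
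One can hope for the same in games with a single equilibrium.
The classic completeness results for \cls{PLS}~\cite{JPY,Krentel,SY} and \cls{PPAD}~\cite{CDT,DGP} leave room for such hopes, since their instances can have many solutions.

For games, Ghosh, Goldberg and Hollender~\cite{GGH} recently located the problem precisely.
Solving a bimatrix game with a unique equilibrium is complete for \cls{UPPAD}, the class defined by End-of-Line instances that are promised to have one solution.
This class contains the promise version of \cls{UEOPL}~\cite{FGMS}.
To believe that these classes are hard, we would like to connect them to problems that we already believe to be hard.

The known cryptographic connection goes through Sink-of-Verifiable-Line (\SVL)~\cite{AKV,BPR}.
Here we are given an exponentially long line, a way to step along it, and a verifier that accepts \emph{exactly} the points of the line.
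We have to find the end.
Bitansky, Paneth and Rosen~\cite{BPR} proved that \SVL\ is hard using indistinguishability obfuscation, and later work used forms of functional encryption instead~\cite{GPS,KS}.\footnote{
Obfuscation can itself be built from a combination of several well-studied assumptions, one of which concerns bilinear pairings~\cite{JLS}.
The two assumptions that we use are not known to imply it.
}
Rosen, Segev and Shahaf~\cite{RSS} showed that there are black-box barriers to deriving the hardness of \SVL\ from generic primitives like injective trapdoor functions, or even from the hardness of \cls{PPAD}.

For \cls{PPAD} itself, obfuscation is no longer needed.
Starting with Choudhuri et al.~\cite{CHK}, a series of papers attached Fiat--Shamir proofs to the points of the line.
These proofs certify either a sumcheck computation~\cite{CHK,JKKZ,KLV} or iterated squaring~\cite{BCH,CHKsq,EFKP,LV}.
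But they give only a \emph{relaxed} form of \SVL, in which the verifier may also accept points off the line as long as those points are hard to find.
This does not suffice for us.
An algorithm that relies on uniqueness is allowed to fail whenever spurious solutions exist, however well they are hidden.

This leads to the question that we study, which is the second open problem of Ghosh, Goldberg and Hollender~\cite{GGH}:
\emph{can the Fiat--Shamir approach give hardness for instances with a unique solution?}
We show that it can.
Our assumptions are the polynomial hardness of learning with errors (\LWE)~\cite{Regev} and the worst-case hardness of iterated squaring~\cite{RSW}.

\section{Summary of Results}

Our main result is Theorem~\ref{thm:main}: under \LWE, a randomized polynomial-time algorithm for \SVL\ gives one for iterated squaring in all explicit finite abelian groups.
If iterated squaring is hard on average for RSA moduli then \SVL\ is also hard on average.
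Section~\ref{sec:background} defines these problems and states the one cryptographic tool that we need, the hash family of Peikert and Shiehian~\cite{PS}.

In Section~\ref{sec:merge}, we use this hash family to merge two batches of claims about exponentiation into one batch of the same size.
For a suitable key, the merged batch is true if and only if both original batches are true (Lemma~\ref{lem:merge}).
In Section~\ref{sec:line}, we deduce that every exponentiation has exactly one accepted certificate (Proposition~\ref{prop:cert}), and we arrange these certificates into a line with no spurious points (Proposition~\ref{prop:line}).
In Section~\ref{sec:hard}, we show that finding the end of this line is hard, and so is finding a unique Nash equilibrium (Corollary~\ref{cor:nash}).

The closest earlier result is by Bitansky et al.~\cite{BCH}, who obtained the hardness of relaxed \SVL\ from \LWE\ and iterated squaring.
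We keep their overall plan, which combines several ideas from the literature.
Halving a claim at its midpoint is due to Pietrzak~\cite{Pietrzak}.
Working with subset products of a batch of claims is due to Block et al.~\cite{BHRRS}.
Turning the recursive prover into a line is due to Choudhuri et al.~\cite{CHKsq,CHK} and Ephraim et al.~\cite{EFKP}.
Using the group order as a trapdoor for the hash function comes from~\cite{BCH,LV}.
Bitansky et al.\ handle the many bad challenges of each round with list-recoverable codes~\cite{HLR}, and show that spurious proofs are hard to find.
We absorb one claim at a time, which leaves a single bad challenge, and show that spurious proofs do not exist.

In Section~\ref{sec:quadratic}, we turn to unimax functions.
We reduce any local search problem to a quadratic pseudo-Boolean function with the same number of local optima (Theorem~\ref{thm:quadratic}).
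So, under our assumptions, even quadratic unimax functions cannot be maximized in polynomial time (Corollary~\ref{cor:unimax}).

\section{Verifiable lines, iterated squaring and hashing}
\label{sec:background}

We write $[n]=\{1,\ldots,n\}$.
A function of $\lambda$ is \emph{negligible} if it is eventually smaller than every inverse polynomial.
A randomized algorithm \emph{solves} a promise problem if it is correct with probability at least $2/3$ on every input that satisfies the promise.

\begin{definition}[Abbot, Kane and Valiant~\cite{AKV}; Bitansky, Paneth and Rosen~\cite{BPR}]
A \emph{line instance} consists of a string $\sigma_0\in\{0,1\}^m$, an integer $T$ in binary, a successor circuit $S:\{0,1\}^m\to\{0,1\}^m$ and a verifier circuit $V:\{0,\ldots,T\}\times\{0,1\}^m\to\{0,1\}$.
We call it \emph{strict} if, for all $t\le T$ and all $\sigma$,
\[
V(t,\sigma)=1 \iff \sigma=S^t(\sigma_0).
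\]
The promise problem \SVL\ is to find $S^T(\sigma_0)$ given a strict instance.
\end{definition}

\noindent Our lines will carry out a long computation in a group.

\begin{definition}
An \emph{explicit group} is a finite abelian group $G$ whose elements are bit strings of a common length, one string per element, given by circuits for membership and multiplication.
The promise problem \IS\ is to compute $x^{2^{2^d}}$ given an explicit group $G$, an element $x\in G$ and an integer $d\geq 1$ in unary.
\end{definition}

\noindent The order of $G$ is not part of the input.
If it were, we could reduce the exponent modulo $|G|$.
The standard example is $G=\mathbb{Z}_N^*$ for an RSA modulus $N$, where the problem underlies the time-lock puzzles of Rivest, Shamir and Wagner~\cite{RSW}.
Class groups of imaginary quadratic fields are another example.
Hardness in any one such family is enough for us.

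By ``assume \LWE'' we mean that decisional learning with errors with polynomial parameters is hard for polynomial-size circuits.
We use this only through \emph{somewhere statistically correlation intractable} hashing, a notion introduced by Canetti et al.~\cite{CCH} to obtain statistically sound zero-knowledge proofs.

\begin{theorem}[Peikert and Shiehian~\cite{PS}]
\label{thm:hash}
Assume \LWE.
For every polynomial $s$ there are randomized polynomial-time algorithms $\Gen$ and $\Gen^*$ that output keys $\kappa$, and functions $h_\kappa:\{0,1\}^{s(\lambda)}\to\{0,1\}^\lambda$ computable from $\kappa$ in deterministic polynomial time, with the following properties.
For every sequence of circuits $B_\lambda:\{0,1\}^{s(\lambda)}\to\{0,1\}^\lambda$ with at most $s(\lambda)$ gates:
\begin{enumerate}
\item[(a)] polynomial-size circuits distinguish $\Gen(1^\lambda)$ from $\Gen^*(1^\lambda,B_\lambda)$ with only negligible advantage, and
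\item[(b)] except with negligible probability, $\kappa\gets\Gen^*(1^\lambda,B_\lambda)$ satisfies $h_\kappa(z)\neq B_\lambda(z)$ for all $z$.
\end{enumerate}
\end{theorem}

\noindent In other words, we can choose the hash function to disagree everywhere with a circuit of our choice, and the key does not reveal that circuit.\footnote{
We use the bootstrapped construction of~\cite{PS}, whose output has $O(n\log n)$ bits in \LWE\ dimension $n$ for any polynomial bound on the circuit size.
To get exactly $\lambda$ bits, take $n=\lceil\sqrt{\lambda}\rceil$, apply the construction to a prefix of the output of $B_\lambda$, and pad with zeros.
}

\section{Merging claims without losing false ones}
\label{sec:merge}

Throughout this section and the next, fix an input $I=(G,x,d)$ of \IS\ and let $\lambda$ be its length.
For $0\le j\le d$, define $F_j:G\to G$ by $F_j(g)=g^{2^{2^j}}$.
Then $F_0$ is squaring, $F_j=F_{j-1}\circ F_{j-1}$ for $j\geq1$, and we want $F_d(x)$.
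We apply $F_j$ to tuples entry by entry.

\begin{definition}
A \emph{claim} is a pair $c=(g,g')\in G^2$.
It is \emph{$j$-true} if $g'=F_j(g)$.
A \emph{batch} is a tuple $C=(c_1,\ldots,c_\lambda)$ of claims, and it is $j$-true if all of its claims are.
The \emph{pattern} $\pat_j(C)\in\{0,1\}^\lambda$ has a $1$ in position $i$ exactly when $c_i$ is not $j$-true.
\end{definition}

\noindent Since $G$ is abelian, $F_j$ is a homomorphism.
So the $j$-true claims form a subgroup of $G^2$.

Patterns may be hard to compute, but they have small circuits.
Let $E_j\in\{1,\ldots,|G|\}$ be congruent to $2^{2^j}$ modulo $|G|$, so that $F_j(g)=g^{E_j}$.
We have $d\le\lambda$ and $E_j\le 2^\lambda$.
Hard-wiring the $E_j$ and using square-and-multiply therefore gives a circuit $B_I$ with
\[
B_I(j,C)=\pat_j(C)\qquad\text{for all $0\le j\le d$ and all batches $C$.}
\]
Its size and its input length are bounded by a polynomial $s(\lambda)$ that does not depend on $I$, and it can be built in polynomial time from $I$ and $|G|$.
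We use Theorem~\ref{thm:hash} with this $s$, padding inputs with zeros.

\begin{definition}
A key $\kappa$ is \emph{sound for $I$} if $h_\kappa(j,C)\neq\pat_j(C)$ for all $0\le j\le d$ and all batches $C$.
\end{definition}

\noindent By Theorem~\ref{thm:hash}(b), almost every key from $\Gen^*(1^\lambda,B_I)$ is sound.
A sound key lets anyone name one pattern that a given batch does not have.
This is enough to absorb an extra claim into the batch: we multiply it into the positions named by the excluded pattern.
Algorithm~\ref{alg:merge} does this for each claim of a second batch in turn.

\begin{algorithm}[htb]
\caption{$\Merge_j(C,D)$}
\label{alg:merge}
\begin{algorithmic}[1]
\Require Batches $C=(c_1,\ldots,c_\lambda)$ and $D$.
\For{each of the $\lambda$ claims $e$ of $D$, in order}
\State $r\gets h_\kappa(j,C)$
\State $C\gets(c_1e^{r_1},\ldots,c_\lambda e^{r_\lambda})$
\EndFor
\State \textbf{return} $C$
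\end{algorithmic}
\end{algorithm}

\begin{lemma}
\label{lem:merge}
If $\kappa$ is sound then, for all batches $C$ and $D$, the batch $\Merge_j(C,D)$ is $j$-true if and only if both $C$ and $D$ are $j$-true.
\end{lemma}

\begin{proof}
Consider one iteration, which replaces $C$ by $C'$ with $c_i'=c_ie^{r_i}$.
It suffices to show that $C'$ is $j$-true if and only if both $C$ and $e$ are.

($\Leftarrow$) The $j$-true claims are closed under multiplication.

($\Rightarrow$) Let $C'$ be $j$-true, and suppose that $e$ is not.
Then $c_i=c_i'e^{-r_i}$ is $j$-true when $r_i=0$ and is not $j$-true when $r_i=1$.
So $\pat_j(C)=r=h_\kappa(j,C)$, which contradicts soundness.
Hence $e$ is $j$-true, and so is every $c_i=c_i'e^{-r_i}$.
\end{proof}

\section{From unique certificates to a unique line}
\label{sec:line}

For $X,Y\in G^\lambda$, write $\langle X,Y\rangle$ for the batch of claims $(X_i,Y_i)$.
Given a proposed midpoint $M\in G^\lambda$, we can trade one batch at level $j\geq 1$ for one batch at level $j-1$:
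\[
\Halve_j(X,M,Y)=(X',Y'),\qquad\text{where}\quad
\langle X',Y'\rangle=\Merge_{j-1}\big(\langle X,M\rangle,\langle M,Y\rangle\big).
\]
A \emph{level-$j$ certificate} is a list $\pi=(Y,M_j,\ldots,M_1)$ of $j+1$ tuples in $G^\lambda$.
It holds a claimed result $\out(\pi)=Y$ and the midpoints $\tail(\pi)=(M_j,\ldots,M_1)$.
Algorithm~\ref{alg:check} checks it by halving until only a single squaring is left.

\begin{algorithm}[htb]
\caption{$\Chk_j(X,\pi)$}
\label{alg:check}
\begin{algorithmic}[1]
\Require A tuple $X\in G^\lambda$ and a string $\pi$.
\State \textbf{reject} unless $\pi$ is a list $(Y,M_j,\ldots,M_1)$ of tuples in $G^\lambda$
\For{$i=j,j-1,\ldots,1$}
\State $(X,Y)\gets\Halve_i(X,M_i,Y)$
\EndFor
\State \textbf{accept} if $Y=F_0(X)$, and \textbf{reject} otherwise
\end{algorithmic}
\end{algorithm}

\begin{proposition}
\label{prop:cert}
Let $\kappa$ be sound.
For every $0\le j\le d$ and $X\in G^\lambda$, there is exactly one $\pi$ that $\Chk_j(X,\pi)$ accepts.
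This certificate, which we call $\cert_j(X)$, has $\out(\cert_j(X))=F_j(X)$.
For $j\ge1$ it is given by
\begin{equation}
\cert_j(X)=\big(Y,\;M,\;\tail(\cert_{j-1}(X'))\big),
\label{eq:cert}
\end{equation}
where $M=F_{j-1}(X)$, $Y=F_{j-1}(M)$ and $(X',Y')=\Halve_j(X,M,Y)$.
\end{proposition}

\begin{proof}
We use induction on $j$.
For $j=0$, only $(F_0(X))$ is accepted.
For $j\ge1$, take any certificate $\pi=(Y,M,\tau)$, where $\tau$ lists the remaining $j-1$ midpoints, and let $(X',Y')=\Halve_j(X,M,Y)$.
Then $\Chk_j(X,\pi)$ accepts exactly when $\Chk_{j-1}(X',(Y',\tau))$ does.
By induction, this happens exactly when
\[
Y'=F_{j-1}(X')\qquad\text{and}\qquad\tau=\tail(\cert_{j-1}(X')).
\]
By Lemma~\ref{lem:merge}, the first condition is equivalent to $M=F_{j-1}(X)$ and $Y=F_{j-1}(M)$.
So there is exactly one choice for $M$, then for $Y=F_j(X)$, and then for $\tau$.
\end{proof}

Equation~\eqref{eq:cert} computes a certificate at level $j$ by three calls at level $j-1$: on $X$, on $M$ and on $X'$.
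The points of our line will be snapshots of this recursion.

\begin{proposition}
\label{prop:line}
Given $I=(G,x,d)$ and any key $\kappa$, we can build a line instance $\Line(I,\kappa)$ with $T=3^d$ in polynomial time, without knowing $|G|$.
If $\kappa$ is sound for $I$ then this instance is strict, and $S^T(\sigma_0)$ contains $F_d(x)$ at a fixed position.
\end{proposition}

\begin{proof}
We describe the intended line for a sound key, and then give $V$ and $S$.
Both will be polynomial-time procedures that use only $I$ and $\kappa$, so their circuits can be built for any key.

\emph{The recursion tree.}
The nodes are the words $v$ over $\{0,1,2\}$ of length at most $d$, and $v$ has level $d-|v|$.
Each node has an input $X_v\in G^\lambda$ and a certificate $\pi_v=\cert_{d-|v|}(X_v)$.
The root $\varepsilon$ has input $(x,\ldots,x)$.
The children of a node $u$ at level $j\ge1$ have inputs
\begin{equation}
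\begin{gathered}
X_{u0}=X_u,\qquad X_{u1}=\out(\pi_{u0}),\\
X_{u2}=\text{first component of }\Halve_j\big(X_u,\out(\pi_{u0}),\out(\pi_{u1})\big).
\end{gathered}
\label{eq:inputs}
\end{equation}
So the input of a node can be computed from the input of its parent and the certificates of its earlier siblings.
By Proposition~\ref{prop:cert}, we also have
\begin{equation}
\pi_u=\big(\out(\pi_{u1}),\;\out(\pi_{u0}),\;\tail(\pi_{u2})\big).
\label{eq:join}
\end{equation}

\emph{The points.}
Identify each $0\le t<T$ with the leaf $t_1\ldots t_d$ given by its ternary digits.
Let
\[
L(t)=\{t_1\ldots t_{i-1}b \mid i\in[d],\ 0\le b<t_i\}
\]
be the set of earlier siblings of nodes on the path to this leaf, and let $L(T)=\{\varepsilon\}$.
The point $\sigma_t$ consists of $t$ followed by the certificates $\pi_v$ for $v\in L(t)$ in lexicographic order, padded with zeros to a common length.
There are at most $2d$ certificates of at most $(d+1)\lambda^2$ bits each, so this length is polynomial.
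Since $L(0)$ is empty, $\sigma_0$ is the all-zero string.
The last point contains $\out(\pi_\varepsilon)=(F_d(x),\ldots,F_d(x))$.

\emph{The verifier.}
On input $(t,\sigma)$, the verifier first checks that $\sigma$ has counter $t$, one candidate certificate for each $v\in L(t)$, and zero padding.
If $t=T$, it runs $\Chk_d$ on $X_\varepsilon$ and the single candidate.
Otherwise it walks from the root to the leaf $t$.
At $u=t_1\ldots t_{i-1}$, it goes through $b=0,\ldots,t_i$.
It computes the input of $ub$ by~\eqref{eq:inputs} from the candidates that it has already checked and, if $b<t_i$, runs $\Chk_{d-i}$ on this input and the candidate for $ub$.
It accepts if every check accepts.

If all earlier candidates are the correct certificates then the computed input is $X_{ub}$.
By Proposition~\ref{prop:cert}, the next candidate then passes if and only if it equals $\pi_{ub}$.
Induction along the walk gives $V(t,\sigma)=1$ if and only if $\sigma=\sigma_t$.
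The case $t=T$ is Proposition~\ref{prop:cert} itself.

\emph{The successor.}
The successor leaves $\sigma$ unchanged unless $\sigma$ has a counter $t<T$ with $V(t,\sigma)=1$.
In that case, the walk above yields the input $X_t$ of the leaf, and one squaring per entry gives $\pi_t=(F_0(X_t))$.
Make this leaf the current node.
While the current node has the form $u2$, its siblings $u0$ and $u1$ are in $L(t)$.
We use~\eqref{eq:join} to replace these three certificates by $\pi_u$, and we move to $u$.
Finally, we increment the counter.

If all digits of $t$ are $2$ then only $\pi_\varepsilon$ remains, and we have produced $\sigma_T$.
Otherwise $t=wa2\ldots2$ for a word $w$ and a digit $a\in\{0,1\}$, and $t+1=w(a+1)0\ldots0$.
The procedure removes the members of $L(t)$ that lie below $wa$ and adds $wa$, which gives exactly $L(t+1)$.
So $S(\sigma_t)=\sigma_{t+1}$ for all $t<T$, and the instance is strict.
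\end{proof}

\section{Hardness of unique lines and unique equilibria}
\label{sec:hard}

One difficulty remains.
To sample a sound key we used $|G|$, and anyone who knows $|G|$ can already solve \IS.
So our reduction will run the solver with an ordinary key, for which the instance might not be strict.
The solver must succeed anyway, since otherwise it would tell the two kinds of keys apart.

Let $A$ be a randomized polynomial-time algorithm or a polynomial-size circuit family.
Say that $A$ \emph{succeeds} on $(I,\kappa)$ if its output on $\Line(I,\kappa)$ has $F_d(x)$ at the position given by Proposition~\ref{prop:line}.
Let $p_A(I)$ be the probability of success when $\kappa\gets\Gen(1^\lambda)$, and let $p^*_A(I)$ be that probability when $\kappa\gets\Gen^*(1^\lambda,B_I)$.

\begin{lemma}
\label{lem:switch}
Assume \LWE.
For every such $A$ there is a negligible function $\nu$ such that, for every input $I$ of length $\lambda$, a key from $\Gen^*(1^\lambda,B_I)$ is sound with probability at least $1-\nu(\lambda)$, and $|p_A(I)-p_A^*(I)|\le\nu(\lambda)$.
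\end{lemma}

\begin{proof}
For each $\lambda$, choose an input of length $\lambda$ that maximizes the probability of an unsound key.
Theorem~\ref{thm:hash}(b), applied to the circuits of these inputs, gives the first bound.

For the second, choose an input $I_\lambda$ of each length that maximizes $|p_A(I)-p_A^*(I)|$.
Consider the circuit that has $I_\lambda$ and its answer $F_d(x)$ hard-wired, takes a key $\kappa$, builds $\Line(I_\lambda,\kappa)$, runs $A$, and accepts if $A$ succeeds.
It has polynomial size, and it distinguishes $\Gen(1^\lambda)$ from $\Gen^*(1^\lambda,B_{I_\lambda})$ with advantage $|p_A(I_\lambda)-p_A^*(I_\lambda)|$.
Its random bits can be fixed without decreasing this advantage.
By Theorem~\ref{thm:hash}(a), the advantage is negligible.
\end{proof}

\begin{theorem}
\label{thm:main}
Assume \LWE.
\begin{enumerate}
\item[(1)] If \SVL\ can be solved in randomized polynomial time then so can \IS.
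\item[(2)] Suppose that we can sample inputs $I=(G,x,d)$ of length $\lambda$ together with $|G|$ in polynomial time, and that polynomial-size circuits given only $I$ compute $F_d(x)$ with negligible probability.
Then we can sample line instances in polynomial time that are strict except with negligible probability, and on which polynomial-size circuits find $S^T(\sigma_0)$ with negligible probability.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $A$ solve \SVL, and add a clock so that it halts in polynomial time on all inputs.
By Proposition~\ref{prop:line}, it succeeds with probability at least $2/3$ whenever the key is sound.
By Lemma~\ref{lem:switch}, every input $I$ has $p_A^*(I)\ge 2/3-\nu(\lambda)$ and thus $p_A(I)\ge 2/3-2\nu(\lambda)$.
So sampling $\kappa\gets\Gen(1^\lambda)$ and running $A$ on $\Line(I,\kappa)$ yields $F_d(x)$ with probability at least $3/5$ once $\lambda$ is large enough.
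Neither step uses $|G|$.
A majority vote over independent runs raises the probability above $2/3$, and the finitely many shorter inputs can be solved directly.

(2) Sample $I$ and $|G|$, build $B_I$, sample $\kappa\gets\Gen^*(1^\lambda,B_I)$, and output $\Line(I,\kappa)$.
Except with negligible probability the key is sound.
In that case the instance is strict, and any circuit $A$ that finds its end succeeds.
The average of $p_A(I)$ is negligible by assumption, since the experiment defining it needs only $I$.
By Lemma~\ref{lem:switch}, the average of $p_A^*(I)$ is negligible too.
\end{proof}

We can now carry this hardness along known reductions.
Each is a polynomial-time many-one reduction that maps instances satisfying one promise to instances satisfying the next.
The problem \SVL\ lies in promise-\cls{UEOPL} and in \cls{UPPAD} (Bitansky, Paneth and Rosen~\cite{BPR}, and Hub\'a\v{c}ek and Yogev~\cite{HY}; see also~\cite[footnote~2]{GGH}).
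Ghosh, Goldberg and Hollender~\cite[Theorems~1.1 and~1.2]{GGH} proved that, in bimatrix games promised to have a unique equilibrium, it is \cls{UPPAD}-hard to find that equilibrium or even an $\epsilon$-equilibrium for some inverse-polynomial $\epsilon$.
Together with Theorem~\ref{thm:main}, this gives:

\begin{corollary}
\label{cor:nash}
Assume \LWE, and assume that \IS\ has no randomized polynomial-time algorithm.
Then promise-\cls{UEOPL} and \cls{UPPAD} contain problems with no randomized polynomial-time algorithm.
In particular, no such algorithm finds the equilibrium of every bimatrix game that has a unique Nash equilibrium.
The same holds for finding an $\epsilon$-equilibrium of these games, for some inverse-polynomial $\epsilon$.
\end{corollary}

\section{Hardness of quadratic functions with a single peak}
\label{sec:quadratic}

A \emph{peak} of a function $f:\{0,1\}^k\to\mathbb{Z}$ is an assignment at which no single flip increases $f$.
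So $f$ is unimax if it has exactly one peak.
To move from lines to quadratic unimax functions, we need a reduction that creates no extra peaks.
It is convenient to start from a general form of local search.

\begin{definition}
An \emph{improvement instance} is a pair of circuits $P:\{0,1\}^n\to\{0,1\}^n$ and $W:\{0,1\}^n\to\{0,\ldots,2^m-1\}$ such that $W(P(y))>W(y)$ whenever $P(y)\neq y$.
Its \emph{solutions} are the fixed points of $P$.
\end{definition}

\noindent Any \cls{PLS} instance has this form, with its local optima as the solutions.
We shift (and if necessary negate) the objective so that it is positive and maximized, let $P$ return an improving neighbour when there is one, and let $P$ send infeasible strings, with $W=0$, to the initial feasible solution.

\begin{theorem}[Appendix~\ref{app:quadratic}]
\label{thm:quadratic}
Given an improvement instance, we can build in polynomial time a quadratic pseudo-Boolean function $f$ with integer coefficients such that restriction to the first $n$ variables is a bijection from the peaks of $f$ to the solutions of the instance.
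\end{theorem}

\noindent The construction uses two copies of a circuit that take turns overwriting each other's input, with weights that decrease along the circuit.
These ideas come from the \cls{PLS}-completeness proofs of Krentel~\cite{Krentel} and of Sch\"affer and Yannakakis~\cite{SY}.
Our task is to make sure that a solution determines every auxiliary variable.

\begin{corollary}
\label{cor:unimax}
Maximizing quadratic unimax functions is at least as hard as \SVL, and as every \cls{PLS} problem restricted to instances with a unique local optimum.
Under the assumptions of Corollary~\ref{cor:nash}, it has no randomized polynomial-time algorithm.
\end{corollary}

\begin{proof}
The claim about \cls{PLS} is immediate from Theorem~\ref{thm:quadratic}, since a unique peak is the global maximum.
Given a strict line instance, call a pair $(t,\sigma)$ valid if $t\le T$ and $V(t,\sigma)=1$.
Let $W$ be $t+1$ on valid pairs and $0$ on all others.
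Let $P$ send invalid pairs to $(0,\sigma_0)$, send valid pairs with $t<T$ to $(t+1,S(\sigma))$, and fix valid pairs with $t=T$.
By strictness, this is an improvement instance whose only solution is $(T,S^T(\sigma_0))$.
Now apply Theorems~\ref{thm:quadratic} and~\ref{thm:main}.
\end{proof}

\section{Conclusion and Future Work}

We showed that the Fiat--Shamir approach can produce hard lines with no spurious points.
So evidence that unique equilibria and unique peaks are hard to find does not have to rest on obfuscation.
It also follows from \LWE\ together with the worst-case hardness of iterated squaring.

We do not know how to remove the second assumption.
In particular, our proof does not upgrade the sumcheck-based results~\cite{CHK,JKKZ,KLV} under their own assumptions.
A sound key hides a small circuit that decides every intermediate claim, and we have no such circuit for partial sums of a general polynomial.
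This also matters for quantum algorithms, which can find the order of a group element and so can solve \IS.
Is \SVL\ hard under \LWE\ alone?
A first step might be to answer this for unimax functions.
Theorem~\ref{thm:quadratic} needs only a unique solution, so there a point of the line may have many certificates, provided that all of them lead to the same end.

\appendix
\section{Quadratic functions with one peak per solution}
\label{app:quadratic}

In this appendix we prove Theorem~\ref{thm:quadratic}.

\subsection{Building the function}

Combine $P$ and $W$ into one circuit with gates of fan-in two, listed in topological order.
By appending gates that copy their input, we may assume that the outputs $P_1,\ldots,P_n$ and $W_0,\ldots,W_{m-1}$ are distinct gates that feed no other gate.
Here $W_j$ is the bit of weight $2^j$.

The function has a \emph{selector} variable $s$ and two \emph{registers} $a\in\{0,1\}$.
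Register $s$ is \emph{active}, and we write $s_1=s$ and $s_0=1-s$.
Register $a$ has three kinds of variables:
\begin{itemize}
\item an input $y^a\in\{0,1\}^n$, where $y^0$ gives the first $n$ variables of $f$;
\item a \emph{fact} $(g,\beta,\gamma)$ for each gate $g$ and bits $\beta,\gamma$, which asserts that the two wires entering $g$ carry $\beta$ and $\gamma$; and
\item a \emph{flag} $\mu^a_{i,\beta}$ for each $i\in[n]$ and bit $\beta$.
\end{itemize}
A variable is \emph{on} if it equals $1$.
Number the facts $z^a_1,\ldots,z^a_K$ in the order of their gates, and let $Z_a=\sum_k z^a_k$.

For each wire $u$ and bit $\beta$ we define an affine expression $[u=\beta]_a$.
If $u$ is the $i$th input, it is $y^a_i$ for $\beta=1$ and $1-y^a_i$ for $\beta=0$.
If $u$ is a gate, it is the sum of those facts of $u$ under which $u$ outputs $\beta$.
If $z^a_k$ is the fact $(g,\beta,\gamma)$ and $g$ reads the wires $u$ and $v$, then its \emph{premises} are $[u=\beta]_a$ and $[v=\gamma]_a$, and its \emph{defect} is
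\[
\delta^a_k=2-[u=\beta]_a-[v=\gamma]_a.
\]
To compare the output of one register with the input of the other, let $p^a_{i,\beta}=[P_i=\beta]_a$, and let $q^a_{i,\beta}$ be the literal that equals $1$ exactly when $y^{1-a}_i\neq\beta$.

Set $\alpha=2K+1$, $\eta=2\alpha+1$, $\rho=\eta+4n$ and $U=\rho K+2$, and define
\begin{align*}
f_0={}&-s+\sum_a\Big(Z_a+\rho\, s_aZ_a+U s_a\sum_{j}2^j[W_j=1]_a\Big)\\
&+\sum_{a,i,\beta}\Big(\mu^a_{i,\beta}\big(\alpha(2p^a_{i,\beta}+2q^a_{i,\beta}-3)-2Z_{1-a}\big)-\eta\,p^a_{i,\beta}\,q^a_{i,\beta}\Big).
\end{align*}
Let $R$ be the sum of the absolute values of the coefficients of $f_0$, and let $w_k=3^{K-k}(R+1)$.
Our function is
\[
f=f_0-\sum_{a,k}w_k\,z^a_k\,\delta^a_k,
\]
and we call the terms $w_kz^a_k\delta^a_k$ the \emph{penalties}.
This function is quadratic and can be built in polynomial time.

Flipping $z^a_k$ changes $f_0$ by at most $R$.
It changes each later defect in its register by at most $2$, and no other defect.
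So everything except its own penalty changes by at most
\begin{equation}
R+2\sum_{l>k}w_l=w_k-1.
\label{eq:dominate}
\end{equation}

\subsection{Finding the peaks}

Call an assignment \emph{consistent} if every fact that is on has both premises equal to $1$.
Each gate has exactly one \emph{correct} fact in register $a$: the one that describes the circuit's run on $y^a$.
By induction along the gates, only correct facts are on in a consistent assignment.
So each $[u=\beta]_a$ is $0$ or $1$, and it is $1$ only if $u$ really carries $\beta$.
The same holds for any initial segment of the gates on which the assignment is consistent.
We say that a gate is \emph{evaluated} if its correct fact is on, and we count input wires as evaluated.

\begin{lemma}
\label{lem:consistent}
Every peak is consistent and has $\mu^a_{i,\beta}=p^a_{i,\beta}q^a_{i,\beta}$ for every flag.
\end{lemma}

\begin{proof}
Suppose that $z^a_k$ is the first fact of its register that violates consistency.
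Its premises concern earlier wires, so they lie in $\{0,1\}$, and hence $\delta^a_k\ge1$.
By~\eqref{eq:dominate}, switching it off increases $f$.
So peaks are consistent.

The coefficient of a flag in $f$ is $\alpha(2p+2q-3)-2Z_{1-a}$, where now $p,q\in\{0,1\}$.
This is at least $\alpha-2K>0$ if $p=q=1$, and at most $-\alpha<0$ otherwise.
\end{proof}

At a consistent assignment, the following flips leave all penalties at zero, so we can judge them by $f_0$ alone:
\begin{enumerate}
\item[(F1)] Switching on the correct fact of an unevaluated gate whose incoming wires are evaluated.
This fact has defect zero, and no fact that is on has a premise about this gate.
\item[(F2)] Switching off the last fact of a register that is on.
\item[(F3)] Flipping an input bit of a register in which no fact is on.
\end{enumerate}

For a solution $y$, define its \emph{canonical assignment} by setting $s=0$ and $y^0=y^1=y$, with exactly the correct facts on and all flags off.

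\begin{lemma}
\label{lem:peak}
Every peak is the canonical assignment of a solution.
\end{lemma}

\begin{proof}
Take a peak with active register $a$, and let $b=1-a$.
We use Lemma~\ref{lem:consistent} throughout.

\emph{Step 1: every gate of register $a$ is evaluated.}
Otherwise, apply (F1) to the first unevaluated gate.
The terms $Z_a+\rho s_aZ_a$ gain $1+\rho$.
The $2n$ flags of register $b$ cost at most $4n$.
At most one $p^a_{i,\beta}$ increases, which costs at most $\eta$.
No other term decreases, so the total gain is at least $1+\rho-4n-\eta=1$.

\emph{Step 2: $y^b=P(y^a)$.}
Suppose that $y^b_i\neq\beta$, where $\beta$ is the $i$th bit of $P(y^a)$.
By Step~1, $p^a_{i,\beta}=q^a_{i,\beta}=1$, so the flag $\mu^a_{i,\beta}$ is on.

If some fact of register $b$ is on, apply (F2) to that register.
This loses $1$ from $Z_b$ and gains at least $2$ through the flags of register $a$.
If it lowers some $p^b_{i',\beta'}$ from $1$ to $0$ then $\mu^b_{i',\beta'}=q^b_{i',\beta'}$, and the further gain is $(\eta-2\alpha)q^b_{i',\beta'}\ge0$.
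So $f$ increases.

If no fact of register $b$ is on, apply (F3) to $y^b_i$.
This lowers $q^a_{i,\beta}$, which gains $\eta-2\alpha=1$.
It also raises $q^a_{i,1-\beta}$, which has no effect because $p^a_{i,1-\beta}=\mu^a_{i,1-\beta}=0$.
Again $f$ increases.
Hence $y^b=P(y^a)$, and all flags of register $a$ are off.

\emph{Step 3: every gate of register $b$ other than $P_1,\ldots,P_n$ is evaluated.}
Otherwise, apply (F1) to the first such gate that is unevaluated.
This is possible because $P_1,\ldots,P_n$ feed no gate.
Since register $b$ is not active and the flags of register $a$ are off, the gain is $1$.

\emph{Step 4: $y^a$ is a solution.}
Otherwise $W(y^b)\ge W(y^a)+1$ by Step~2.
By Steps~1 and~3, the gates $W_j$ are evaluated in both registers.
So flipping $s$ gains at least $U-\rho K-1=1$.

\emph{Step 5: the remaining variables are canonical.}
We now have $y^a=y^b=y$ with $P(y)=y$.
If a gate $P_i$ of register $b$ were unevaluated then (F1) would raise $p^b_{i,\beta}$ for $\beta=y_i$.
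Since $q^b_{i,\beta}=\mu^b_{i,\beta}=0$, this would gain $1$.
So both registers are fully evaluated, and all flags are off.
The two registers are now identical, so flipping $s$ changes $f$ only through the term $-s$.
Hence $s=0$.
\end{proof}

\begin{lemma}
\label{lem:canonical}
The canonical assignment of every solution $y$ is a peak.
\end{lemma}

\begin{proof}
At this assignment all penalties are zero.
The pair $(p^a_{i,\beta},q^a_{i,\beta})$ is $(1,0)$ for $\beta=y_i$ and $(0,1)$ otherwise.
We check each kind of flip.
\begin{itemize}
\item Flipping $s$ loses $1$.
\item Switching on a flag loses at least $\alpha$.
\item Switching on an incorrect fact $z^a_k$ incurs a penalty of at least $w_k$, so it is a net loss by~\eqref{eq:dominate}.
\item Switching off a correct fact loses $1$ from $Z_a$.
No other term of $f_0$ increases, since all flags are off and all products $pq$ stay zero.
The defects of the facts that remain on can only grow.
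\item Flipping $y^a_i$ raises one product $p^{1-a}_{i,\beta}q^{1-a}_{i,\beta}$ to $1$, which loses $\eta$.
Again, the defects of the facts that are on can only grow.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
By Lemmas~\ref{lem:peak} and~\ref{lem:canonical}, the peaks of $f$ are exactly the canonical assignments.
Each solution $y$ has exactly one of these, and it has $y^0=y$.
\end{proof}

\end{document}
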